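\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kos}{Kos}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Dsg}{\mathrm{D}_{\mathrm{sg}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hh}{\widehat{h}}

\title[Tor over Artinian complete intersections]{Vanishing patterns of Tor over Artinian complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Tor is not rigid over Artinian complete intersections, and we determine how it can vanish over these rings. Every finite sequence of non-negative integers occurs as the sequence of lengths of $\Tor_1(M,N),\ldots,\Tor_n(M,N)$. We also classify the sets $\{i\ge 1\mid \Tor_i(M,N)=0\}$, and the pairs of polynomials which give the lengths of the high even and odd Tor modules. All of these patterns also occur over complete intersection domains of any positive dimension with an isolated singularity.
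\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Definitions}
Local rings are commutative and noetherian, modules over them are finitely generated, and $k$ is a field. We write $\ell(-)$ for length. Complexes are indexed homologically, with $X[s]_i=X_{i-s}$.

\begin{definition}
Let $M$ and $N$ be modules over a local ring $R$. Their \emph{vanishing set} is
\[ Z(M,N)=\{\,i\ge 1\mid \Tor_i^R(M,N)=0\,\}. \]
The pair $(M,N)$ is \emph{rigid} if $i\in Z(M,N)$ implies $i+1\in Z(M,N)$. We say that \emph{Tor is rigid over $R$} if every pair is rigid.
\end{definition}

\begin{remark}\label{rem:known}
The following is known about complete intersections.
\begin{itemize}
\item Tor is rigid over regular local rings, by Auslander \cite{Aus} and Lichtenbaum \cite{Lic}. In codimension $c$, the vanishing of $c+1$ consecutive Tor modules forces that of all later ones \cite{Mur}. For refinements see \cite{Jor,AB,Dao}.
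\item The standard non-rigid pair is $R/(x),R/(y)$ over $R=k[[x,y]]/(xy)$. It has no counterpart of finite length: over a hypersurface, a pair with one member of finite length is rigid \cite{HW}.
\item Let $R$ be an Artinian complete intersection and let $N$ have complexity $c\ge1$, that is, let its $i$-th Betti number grow like $i^{c-1}$. Bergh and Jorgensen \cite{BJ} proved that if $Z(M,N)$ contains $c$ consecutive integers, then it contains all positive integers.
\item Tor is rigid over $k[t_1,\ldots,t_n]/(t_1^p,\ldots,t_n^p)$ in characteristic $p$. Indeed, this ring is a group algebra, so $\Tor_i(M,N)\cong\Tor_i(k,M\otimes_kN)$.
\item For graded modules over a graded Artinian complete intersection, the lengths of the high even and odd Tor modules are given by polynomials with the same leading term. This is a case of a theorem of Jorgensen, \c{S}ega and Thompson \cite{JST}.
\end{itemize}
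\end{remark}

These facts raise the question whether Tor is rigid over every Artinian complete intersection, which as far as we know has remained open. We answer it negatively. Our rings are quotients of the following one.

\begin{definition}\label{def:Q}
Fix integers $m\ge c\ge2$ and put $q=m-c$. In the polynomial ring $S=k[a_0,\ldots,a_{m+c-2},x_0,\ldots,x_{m-1}]$ consider the quadrics
\[ f_i=\sum_{j=0}^{m-1}a_{i+j}x_j\qquad(0\le i\le c-1). \]
We let $(Q,\fm)$ be the localization of $S/(f_0,\ldots,f_{c-1})$ at the origin, and we put
\[ U=Q/(a_0,\ldots,a_{m+c-2}),\qquad V=Q/(x_0,\ldots,x_{m-1}). \]
\end{definition}

The Tor modules to be realized are prescribed by linear algebra.

\begin{definition}\label{def:H}
Let $E$ be the exterior algebra over $k$ on generators $\xi_0,\ldots,\xi_{c-1}$ of degree $1$. Let $\Gamma$ be the divided power algebra over $k$ on generators $y_0,\ldots,y_{c-1}$ of degree $2$. Write $\chi_i$ for the operator $\partial/\partial y_i$ on $\Gamma$, which lowers the divided power of $y_i$ by one. For a finite dimensional graded left $E$-module $L$, we denote by $H(L)$ the homology of the complex
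\[ C(L)=\Big(L\otimes_k\Gamma,\ \sum_i\xi_i\otimes\chi_i\Big), \]
graded by total degree. We call $L$ \emph{balanced} if $\sum_s(-1)^s\dim_kL_s=0$.
\end{definition}

\begin{remark}
Heitmann \cite{Hei} constructed a non-rigid module of finite projective dimension. Jorgensen and \c{S}ega \cite{JS} found unexpected vanishing patterns over Artinian Gorenstein rings which are not complete intersections.

Our method is closest to the way in which Roberts and Srinivas \cite{RS} obtain the modules of Dutta, Hochster and McLaughlin \cite{DHM}: a module of finite length exists because a class in a Grothendieck group vanishes. Lemmas \ref{lem:triangulated} and \ref{lem:sum} are known in substance, from Thomason's work on dense subcategories \cite{Tho} and from \cite{Orl,Tak}; we include proofs. The functor $K$ of \S3 is a version of the Bernstein--Gelfand--Gelfand construction for cohomology operators, as used in \cite{AI,ABIM}.
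\end{remark}

\subsection{Statement of the Results}
The field $k$ is arbitrary, except in \S6. The construction is carried out in \S3 and \S4, where we prove:

\begin{theorem*}[see \ref{thm:realize}]
Let $L$ be a balanced $E$-module with $L_s=0$ for $s>c$. There are an Artinian complete intersection $R$ of embedding dimension $3c-1$ and $R$-modules $M,N$ such that $\Tor_i^R(M,N)\cong H_i(L)$ for all $i\ge1$.
\end{theorem*}

In \S5 we draw the consequences. The smallest case answers the question above.

\begin{theorem*}[see \ref{thm:nonrigid}]
There are modules $M,N$ over an Artinian complete intersection $R$ of embedding dimension $5$ such that, for $i\ge1$,
\[ \Tor_i^R(M,N)\cong\begin{cases}0&\text{if $i$ is odd,}\\ k&\text{if $i$ is even.}\end{cases} \]
\end{theorem*}

When the ring is allowed to vary, we obtain three complete descriptions.

\begin{theorem*}[see \ref{thm:segments}, \ref{thm:sets} and \ref{thm:polys}]
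Let $(M,N)$ range over the pairs of modules over Artinian complete intersections with residue field $k$.
\begin{enumerate}
\item For every $n$, the sequence $\big(\ell(\Tor_i(M,N))\big)_{1\le i\le n}$ takes every value in $\mathbb{Z}_{\ge0}^n$.
\item The sets $Z(M,N)$ are exactly the set of all positive integers, the finite sets, and the sets which differ by a finite set from the odd or from the even positive integers.
\item The pairs of polynomials giving $\ell(\Tor_{2n}(M,N))$ and $\ell(\Tor_{2n+1}(M,N))$ for $n\gg0$ are exactly the pairs of integer-valued polynomials which are non-negative for $n\gg0$.
\end{enumerate}
\end{theorem*}

The same statements hold for Ext. By (3), the theorem of \cite{JST} quoted above fails without the grading. We also show that the bound of Bergh and Jorgensen is sharp for every complexity (Theorem \ref{thm:gap}).

Finally, \S6 deals with rings of positive dimension.

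\begin{theorem*}[see \ref{thm:domain} and \ref{cor:curve}]
Let $k$ be algebraically closed and let $d\ge1$. All the above patterns of Tor occur over $d$-dimensional complete intersection domains with an isolated singularity, with $M$ of finite length and $N$ maximal Cohen--Macaulay. In particular Tor need not be rigid over a one-dimensional complete intersection domain.
\end{theorem*}

The proofs rest on two properties of $U$. First, its Tate homology with $V$ vanishes in $c$ consecutive degrees. Second, its support meets the singular locus of $Q$ only in the closed point. The second property allows us to replace a balanced extension of shifts of $U$ by a module of finite length, without changing Tate homology. The steps are as follows:
\[
\boxed{\begin{array}{c}\text{$E$-module}\\ L\end{array}}
\xrightarrow{\ \ref{lem:K}\ }
\boxed{\begin{array}{c}\text{complex}\\ \text{over $Q$}\end{array}}
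\xrightarrow{\ \ref{lem:balanced}\ }
\boxed{\begin{array}{c}\text{$Q$-module of}\\ \text{finite length}\end{array}}
\xrightarrow{\ \ref{lem:basechange}\ }
\boxed{\begin{array}{c}\text{module over an}\\ \text{Artinian ring}\end{array}}
\]

\section{Preliminaries}

We begin with the singularities of $Q$.

\begin{lemma}\label{lem:Q}
The sequence $f_0,\ldots,f_{c-1}$ is regular, and $S/(f_0,\ldots,f_{c-1})$ is smooth over $k$ at every prime which does not contain all the $x_j$. Consequently:
\begin{enumerate}
\item $Q$ is a complete intersection of dimension $2m-1$.
\item $V$ is a regular local ring of dimension $\dim Q-q$.
\item $U_\fp$ has finite projective dimension over $Q_\fp$ for every prime $\fp\ne\fm$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fp\subset S$ be a prime containing the $f_i$. If $\fp$ contains all the $x_j$, then its height is at least $m\ge c$. Otherwise let $j$ be minimal with $x_j\notin\fp$. For $0\le i,i'\le c-1$ we have
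\[ \partial f_i/\partial a_{j+i'}=x_{j+i'-i}, \]
where $x_l=0$ if $l$ is out of range. Modulo $\fp$, this $c\times c$ matrix is triangular with diagonal entries $x_j$. By the Jacobian criterion, the $f_i$ cut out a smooth subscheme of codimension $c$ near $\fp$. So the homogeneous ideal $(f_0,\ldots,f_{c-1})$ has height $c$. This proves the first assertion and (1).

The ring $V$ is a localization of $k[a_0,\ldots,a_{m+c-2}]$ at the origin, which gives (2). A prime $\fp\ne\fm$ in the support of $U$ contains all the $a_l$, hence not all the $x_j$. So $Q_\fp$ is regular, which gives (3).
\end{proof}

Let $\Db(Q)$ be the derived category of complexes of $Q$-modules with finitely generated total homology. The singularity category $\Dsg(Q)$ is its Verdier quotient by the perfect complexes.

\begin{definition}
We denote by $\cF$ the full subcategory of $\Dsg(Q)$ consisting of the objects which are isomorphic in $\Dsg(Q)$ to a module of finite length, placed in degree $0$.
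\end{definition}

\begin{lemma}\label{lem:module}
Every complex $A\in\Db(Q)$ with homology of finite length belongs to $\cF$.
\end{lemma}

\begin{proof}
We may take $A$ to be a bounded complex of finitely generated modules. Suppose that $A_j$ has finite length for all $j>i$. Then the boundaries in $A_i$ have finite length, and hence so do the cycles. By the Artin--Rees lemma, $\fm^tA_i$ contains no nonzero cycle if $t$ is large. So $\fm^tA_i\to d(\fm^tA_i)$ is an acyclic subcomplex, and after dividing by it the module $A_i$ has finite length too. By descending induction we may assume that all terms of $A$ have finite length.

Choose a system of parameters $z$ of $Q$ which annihilates these terms. Then $A$ is a complex over the Artinian Gorenstein ring $\overline Q=Q/(z)$. Over a Gorenstein ring, every object of the singularity category is isomorphic to a maximal Cohen--Macaulay module \cite[Theorem 4.4.1]{Buc}. So $A$ is isomorphic in $\Dsg(\overline Q)$ to a $\overline Q$-module. Since $\overline Q$ is perfect over $Q$, restriction of scalars induces a functor $\Dsg(\overline Q)\to\Dsg(Q)$, and the lemma follows.
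\end{proof}

\begin{lemma}\label{lem:triangulated}
$\cF$ is a triangulated subcategory of $\Dsg(Q)$. In particular, if $X$ and $X\oplus Y$ belong to $\cF$, then so does $Y$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:module}, $\cF$ is closed under shifts. Let $\varphi:A\to B$ be a morphism in $\Dsg(Q)$ between modules of finite length. We must show that its cone lies in $\cF$. Write $\varphi=s^{-1}u$, where $u:A\to B'$ is a morphism in $\Db(Q)$ and
\[ B\xrightarrow{\,s\,}B'\xrightarrow{\,p\,}P\xrightarrow{\,w\,}B[1] \]
is an exact triangle in $\Db(Q)$ with $P$ perfect.

Choose a system of parameters $z_1,\ldots,z_n$ annihilating $A$. Put $P_0=P$ and $P_j=\Kos(z_j)\otimes_Q P_{j-1}[-1]$, where $\Kos$ denotes the Koszul complex. There are exact triangles
\[ P_j\longrightarrow P_{j-1}\xrightarrow{\,z_j\,}P_{j-1}\longrightarrow P_j[1]. \]
Since $z_j$ annihilates every morphism with source $A$, the morphism $pu$ lifts successively to $P_1,\ldots,P_n$. Thus $pu=rv$ for some $v:A\to P_n$ and $r:P_n\to P$. The complex $P_n$ is perfect and has homology of finite length.

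Complete $wr$ to an exact triangle
\[ B\xrightarrow{\,s'\,}B''\xrightarrow{\,p'\,}P_n\xrightarrow{\,wr\,}B[1], \]
and choose $h:B''\to B'$ with $hs'=s$ and $ph=rp'$. As $wrv=wpu=0$, we can write $v=p'u'$ with $u':A\to B''$. Then $p(u-hu')=0$, so $u-hu'=sb$ for some $b:A\to B$. After replacing $u'$ by $u'+s'b$ we have $hu'=u$.

It follows that $\varphi=(s')^{-1}u'$ in $\Dsg(Q)$. So the cone of $\varphi$ is isomorphic to the cone of $u'$. The latter has homology of finite length, and Lemma \ref{lem:module} applies.
\end{proof}

\begin{lemma}\label{lem:sum}
If $s-t$ is odd, then $U[s]\oplus U[t]$ belongs to $\cF$.
\end{lemma}

\begin{proof}
Let $n=\dim Q$ and let $X=\Omega^nU$ be the $n$-th syzygy of $U$. By Lemma \ref{lem:Q}(3), $X$ is locally free away from $\fm$. So $\Ext^1_Q(X,\Omega X)$ has finite length, and some system of parameters $z=z_1,\ldots,z_n$ annihilates it. Multiplication by $z_j$ on $X$ then factors through the free cover of $X$. Therefore $z_j$ acts as zero on $U\cong X[n]$ in $\Dsg(Q)$. Taking cones one at a time, we find
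\[ \Kos(z)\otimes_QU\cong\bigoplus_{j=0}^nU[j]^{\oplus\binom nj}\quad\text{in }\Dsg(Q). \]
By Lemma \ref{lem:module}, $\cF$ thus contains an object of the form $U\oplus U'$. The cone of its endomorphism $0\oplus\mathrm{id}_{U'}$ is $U\oplus U[1]$, which lies in $\cF$ by Lemma \ref{lem:triangulated}.

If $U\oplus U[t]$ lies in $\cF$, then so does $U\oplus U[t+2]$, because of the isomorphism
\[ (U\oplus U[t])\oplus(U\oplus U[1])[t+1]\ \cong\ (U\oplus U[t+2])\oplus(U\oplus U[1])[t]. \]
This settles the case where $s=0$ and $t>0$. The other cases follow by shifting.
\end{proof}

\section{Computing Tor over $Q$}

Let $W=\Omega^qV$. This is a maximal Cohen--Macaulay $Q$-module by Lemma \ref{lem:Q}(2), and $W=V$ when $m=c$. The aim of this section is the following result.

\begin{theorem}\label{thm:overQ}
Let $L$ be a balanced $E$-module and let $\sigma$ be an integer such that $L_s=0$ for $s>\sigma$. There are a $Q$-module $M$ of finite length and $Q$-linear maps
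\[ \Tor_i^Q(M,W)\longrightarrow H_i(L)\qquad(i\ge1) \]
which are injective for $i\ge\sigma-c$ and bijective for $i>\sigma-c$. Here $Q$ acts on $H_i(L)$ through $k$.
\end{theorem}

We first recall Tate homology with coefficients in $V$, in the form in which we need it.

\begin{lemma}\label{lem:tate}
There are functors $\hh_i$ $(i\in\mathbb Z)$ from $\Dsg(Q)$ to $Q$-modules, with $\hh_i(X[1])\cong\hh_{i-1}(X)$, and for every $X\in\Db(Q)$ there are exact sequences
\begin{equation}\label{eq:les}
\Ext_Q^{q-1-i}(V,X)\longrightarrow\hh_i(X)\longrightarrow\Tor_i^Q(X,V)\longrightarrow\Ext_Q^{q-i}(V,X).
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be the minimal free resolution of $V$ and put $F^*=\Hom_Q(F,Q)$. The ring $V$ is a Gorenstein quotient of codimension $q$ of the Gorenstein ring $Q$. Hence $\Ext^j_Q(V,Q)$ is isomorphic to $V$ for $j=q$ and is zero otherwise \cite[\S3.3]{BH}. So there is a quasi-isomorphism $F\to F^*[q]$. Its cone, shifted by $-1$, is an acyclic complex $T$ of finitely generated free modules. It sits in a degreewise split exact sequence
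\begin{equation}\label{eq:T}
0\longrightarrow F^*[q-1]\longrightarrow T\longrightarrow F\longrightarrow0.
\end{equation}

For a bounded complex $X$ of finitely generated modules, put $\hh_i(X)=H_i(X\otimes_QT)$. If $X$ is acyclic, then these groups vanish, as $X$ is bounded and the terms of $T$ are free. If the terms of $X$ are free, then they vanish, as $X$ is bounded and $T$ is acyclic. So the homological functors $\hh_i$ descend to $\Dsg(Q)$. Finally $X\otimes_QF^*\cong\Hom_Q(F,X)$, so tensoring \eqref{eq:T} with $X$ and taking homology gives \eqref{eq:les}.
\end{proof}

Next we turn $E$-modules into complexes over $Q$. Both $a_0,\ldots,a_{m+c-2}$ and $f_0,\ldots,f_{c-1}$ are regular sequences in $S$, and $f_i=\sum_jx_ja_{i+j}$. In this situation Tate's theorem \cite[Theorem 4]{Tat} states that $U$ has the free resolution
\[ G=Q\otimes_k\Lambda(e_0,\ldots,e_{m+c-2})\otimes_k\Gamma,\qquad de_l=a_l,\qquad dy_i=\sum_jx_je_{i+j}, \]
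where the $e_l$ are exterior variables of degree $1$. Explicitly, $d$ is the Koszul differential in the $e_l$ plus the operator $\sum_{i,j}x_je_{i+j}\chi_i$. So the $\chi_i$ commute with $d$, as well as with each other.

\begin{definition}
For a finite dimensional graded $E$-module $L$, we let $K(L)$ be the complex $L\otimes_kG$ with differential
\[ D(\omega\otimes u)=(-1)^{|\omega|}\,\omega\otimes du+\sum_i\xi_i\omega\otimes\chi_iu. \]
\end{definition}

In $D^2$ the mixed terms cancel, and $\sum_{i,j}\xi_i\xi_j\otimes\chi_i\chi_j=0$. So $K(L)$ is a bounded below complex of finitely generated free $Q$-modules. The functor $K$ is exact, and $K(k[s])=G[s]$ is quasi-isomorphic to $U[s]$. A composition series of $L$ therefore exhibits $K(L)$ as an iterated extension of the objects $U[s]$, where $U[s]$ occurs $\dim_kL_s$ times. In particular $K(L)\in\Db(Q)$.

\begin{lemma}\label{lem:K}
Suppose that $L_s=0$ for $s>\sigma$. There are $Q$-linear maps $\hh_i(K(L))\to H_i(L)$ which are injective for $i\ge\sigma-c$ and bijective for $i>\sigma-c$.
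\end{lemma}

\begin{proof}
The $x_j$ vanish in $V$. So $G\otimes_QV$ is the tensor product of $\Gamma$, with zero differential, and the Koszul complex on the regular system of parameters $a_0,\ldots,a_{m+c-2}$ of $V$. Hence the projection $G\otimes_QV\to\Gamma$ is a quasi-isomorphism. It commutes with the $\chi_i$, so it induces a chain map $K(L)\otimes_QV\to C(L)$, natural in $L$. This map is a quasi-isomorphism, by induction on $\dim_kL$ and the five lemma. Thus
\[ \Tor_i^Q(K(L),V)\cong H_i(L)\qquad\text{for all }i. \]

The sequence $x_0,\ldots,x_{m-1}$ annihilates $V$ and is regular on $U$. So $\Ext_Q^j(V,U)=0$ for $j<m$. Since $K(L)$ is an iterated extension of objects $U[s]$ with $s\le\sigma$, we obtain
\[ \Ext_Q^j(V,K(L))=0\qquad\text{for }j<m-\sigma. \]
Now take $X=K(L)$ in \eqref{eq:les} and recall that $m-q=c$. The first term vanishes for $i\ge\sigma-c$, and the last term vanishes for $i>\sigma-c$.
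\end{proof}

\begin{lemma}\label{lem:balanced}
If $L$ is balanced, then $K(L)$ belongs to $\cF$.
\end{lemma}

\begin{proof}
For an arbitrary $L$ put $B(L)=\bigoplus_sU[s+1]^{\oplus\dim_k L_s}$. We claim that $K(L)\oplus B(L)$ lies in $\cF$. If $\dim_kL=1$, this is Lemma \ref{lem:sum}. An exact sequence $0\to L'\to L\to L''\to0$ gives an exact triangle
\[ K(L')\oplus B(L')\longrightarrow K(L)\oplus B(L)\longrightarrow K(L'')\oplus B(L'')\longrightarrow, \]
so the claim follows by induction from Lemma \ref{lem:triangulated}.

If $L$ is balanced, then the summands of $B(L)$ can be arranged in pairs $U[s]\oplus U[t]$ with $s-t$ odd. So $B(L)\in\cF$ by Lemma \ref{lem:sum}, and then $K(L)\in\cF$ by Lemma \ref{lem:triangulated}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:overQ}]
By Lemmas \ref{lem:balanced} and \ref{lem:triangulated}, there is a module $M$ of finite length with $M\cong K(L)[q]$ in $\Dsg(Q)$. As $M$ is a module, $\Ext^j_Q(V,M)=0$ for $j<0$. So \eqref{eq:les} gives $\hh_j(M)\cong\Tor_j^Q(M,V)$ for $j>q$. For $i\ge1$ we find
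\[ \Tor_i^Q(M,W)\cong\Tor_{i+q}^Q(M,V)\cong\hh_{i+q}(M)\cong\hh_i(K(L)), \]
and Lemma \ref{lem:K} completes the proof.
\end{proof}

\section{Passing to an Artinian quotient}

Because $M$ has finite length, Theorem \ref{thm:overQ} descends to dimension zero.

\begin{theorem}\label{thm:realize}
Let $c\ge2$ and let $L$ be a balanced $E$-module with $L_s=0$ for $s>\sigma$. There are an Artinian local complete intersection $R$, with residue field $k$ and embedding dimension $3c-1$, and $R$-modules $M,N$ with the following properties.
\begin{enumerate}
\item For $i\ge1$ there are $R$-linear maps $\Tor_i^R(M,N)\to H_i(L)$, which are injective for $i\ge\sigma-c$ and bijective for $i>\sigma-c$.
\item $N$ is cyclic and has Poincar\'e series $(1-t)^{-c}$. In particular it has complexity $c$.
\item $\Ext_R^i(M,N)\cong\Hom_R(\Tor_i^R(M,N),R)$ for all $i$.
\end{enumerate}
\end{theorem}

We isolate the change of rings, as it is needed again in \S6.

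\begin{lemma}\label{lem:basechange}
Let $g$ be a $Q$-regular sequence in $\fm$ which annihilates a $Q$-module $M$. Put $R=Q/(g)$ and $N=W/gW$. Then $N$ is a maximal Cohen--Macaulay $R$-module with the same Betti numbers as the $Q$-module $W$, and
\[ \Tor_i^R(M,N)\cong\Tor_i^Q(M,W)\qquad\text{for all }i. \]
\end{lemma}

\begin{proof}
As $W$ is maximal Cohen--Macaulay, $g$ is regular on $W$. So $N$ is maximal Cohen--Macaulay and $\Tor_i^Q(R,W)=0$ for $i>0$. If $F'$ is the minimal free resolution of $W$, then $R\otimes_QF'$ is therefore the minimal free resolution of $N$ over $R$. Finally $M\otimes_R(R\otimes_QF')=M\otimes_QF'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
Take $m=c$ in Definition \ref{def:Q}, so that $W=V$ and $Q$ has embedding dimension $3c-1$. Let $M$ be given by Theorem \ref{thm:overQ}. Choose a system of parameters $g$ in $\fm^2$ which annihilates $M$, and put $R=Q/(g)$ and $N=V/gV$. Then $R$ is an Artinian complete intersection of embedding dimension $3c-1$, and (1) follows from Lemma \ref{lem:basechange}.

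Tate's theorem, applied to the inclusion $(f_0,\ldots,f_{c-1})\subset(x_0,\ldots,x_{c-1})$, resolves $V$ over $Q$ with $c$ exterior variables of degree $1$ and $c$ divided power variables of degree $2$. The coefficients of the differential are the $x_j$ and the $a_l$, so this resolution is minimal. Hence $V$ has Poincar\'e series $(1+t)^c/(1-t^2)^c=(1-t)^{-c}$. By Lemma \ref{lem:basechange} so does $N$, which is (2).

The ring $N=V/gV$ is an Artinian complete intersection and a quotient of $R$. So $\Hom_R(N,R)\cong N$. As $R$ is self-injective,
\[ \Ext^i_R(M,N)\cong\Ext^i_R(M,\Hom_R(N,R))\cong\Hom_R(\Tor_i^R(M,N),R).\qedhere \]
\end{proof}

\section{The possible patterns of Tor}

In this section all rings are local with residue field $k$. By Matlis duality, each result about Tor has an identical counterpart for Ext. In fact, by Theorem \ref{thm:realize}(3), the same pairs of modules serve for both.

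We feed two families of $E$-modules into Theorem \ref{thm:realize}:
\begin{align*}
A_e&=E/(\xi_{c-e},\ldots,\xi_{c-1})&&(1\le e\le c-1),\\
D_j&=E/(\xi_1,\ldots,\xi_{c-1})^{j+1}&&(j\ge0).
\end{align*}
They are free over $\Lambda(\xi_0)$, hence balanced. So is any finite direct sum of their shifts. Note that $D_j$ vanishes in degrees above $j+1$, and that $D_0=A_{c-1}$.

\begin{lemma}\label{lem:explicit}
The homology of these modules is as follows.
\begin{enumerate}
\item $H_i(A_e)$ has dimension $\binom{n+e-1}{e-1}$ if $i=2n\ge0$, and is zero otherwise.
\item $H_0(D_j)=k$, and $H_i(D_j)=0$ unless $i\in\{0\}\cup\{j+2,j+4,\ldots\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{app}.
\end{proof}

\begin{theorem}\label{thm:nonrigid}
There are modules $M,N$ over an Artinian complete intersection $R$ of embedding dimension $5$ such that $\Tor_i^R(M,N)=0$ for all odd $i$ and $\Tor_i^R(M,N)\cong k$ for all even $i>0$.
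\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:realize} with $c=2$, $L=A_1$ and $\sigma=1$, and use Lemma \ref{lem:explicit}(1).
\end{proof}

\begin{theorem}\label{thm:segments}
Let $n\ge 1$ and let $b_1,\ldots,b_n$ be non-negative integers. There are modules $M,N$ over an Artinian complete intersection $R$ of embedding dimension $3n+2$ such that
\[ \Tor_i^R(M,N)\cong k^{b_i}\qquad\text{for }1\le i\le n. \]
\end{theorem}

\begin{proof}
Take $c=n+1$ and
\[ L=\bigoplus_{i=1}^nD_{n-i}[i]^{\oplus b_i}. \]
By Lemma \ref{lem:explicit}(2), the homology of $D_{n-i}[i]$ consists of one copy of $k$ in degree $i$ and a part in degrees at least $n+2$. So $H_i(L)\cong k^{b_i}$ for $1\le i\le n$. Since $L$ vanishes in degrees above $n+1$, Theorem \ref{thm:realize} applies with $\sigma=c$.
\end{proof}

For the two classifications which follow, we need the known restrictions on Tor.

\begin{lemma}\label{lem:necessary}
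Let $M,N$ be modules over an Artinian complete intersection $R$. There are polynomials $p_0,p_1$ such that
\[ \ell(\Tor^R_{2n}(M,N))=p_0(n),\qquad\ell(\Tor^R_{2n+1}(M,N))=p_1(n)\qquad\text{for }n\gg0. \]
If $p_0=p_1=0$, then $\Tor_i^R(M,N)=0$ for all $i\ge1$.
\end{lemma}

\begin{proof}
Put $N'=\Hom_R(N,R)$. The modules $\Tor_i^R(M,N)$ and $\Ext^i_R(M,N')$ have the same length. By Gulliksen's theorem \cite{Gul}, $\Ext^*_R(M,N')$ is a finitely generated graded module over a polynomial ring over $R$ in finitely many variables of degree $2$. This gives the polynomials. By \cite[Theorem 4.7]{AB}, over a complete intersection the vanishing of $\Ext_R^i(M,N')$ for $i\gg0$ implies its vanishing for all $i>\operatorname{depth}R-\operatorname{depth}M$. This gives the last assertion.
\end{proof}

\begin{theorem}\label{thm:sets}
A set $\Sigma$ of positive integers is the vanishing set of a pair of modules over an Artinian complete intersection if and only if one of the following holds:
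\begin{enumerate}
\item $\Sigma$ consists of all positive integers;
\item $\Sigma$ is finite;
\item $\Sigma$ differs by a finite set from the odd positive integers, or from the even positive integers.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $p_0,p_1$ be the polynomials attached to a pair by Lemma \ref{lem:necessary}. If both are zero, then the vanishing set is as in (1). If neither is zero, it is as in (2). If exactly one is zero, it is as in (3).

Conversely, case (1) is realized by $L=0$ in Theorem \ref{thm:realize}, or simply by free modules. In the other cases there are an integer $n\ge1$ and a nonempty set $\Pi\subset\mathbb Z/2$ such that an integer $i>n$ lies outside $\Sigma$ exactly when its parity lies in $\Pi$. For $1\le i\le n$ choose $j(i)\in\{n-i,\,n-i+1\}$ such that the parity of $i+j(i)$ lies in $\Pi$. Take $c=n+3$ and
\[ L=\bigoplus_{\substack{1\le i\le n\\ i\notin\Sigma}}D_{j(i)}[i]\ \oplus\bigoplus_{\substack{s\in\{n+1,\,n+2\}\\ s\notin\Sigma}}D_0[s]. \]
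This module vanishes in degrees above $c$. So Theorem \ref{thm:realize} gives a pair with $\Tor_i^R(M,N)\cong H_i(L)$ for all $i\ge1$.

By Lemma \ref{lem:explicit}(2), the homology of $D_{j(i)}[i]$ is nonzero in degree $i$. Its remaining homology lies in degrees above $n$ whose parity is in $\Pi$. By Lemma \ref{lem:explicit}(1), the homology of the second direct sum is nonzero exactly in the degrees above $n$ whose parity is in $\Pi$. Hence, for $i\ge1$, we have $H_i(L)=0$ if and only if $i\in\Sigma$.
\end{proof}

\begin{theorem}\label{thm:polys}
A pair of polynomials $(p_0,p_1)$ occurs in Lemma \ref{lem:necessary} if and only if both are integer-valued and non-negative for large arguments.
\end{theorem}

\begin{proof}
The condition is clearly necessary. For $e\ge1$ and $s\ge0$ consider the polynomial
\[ \beta_{e,s}(n)=\binom{n-s+e-1}{e-1}. \]
We claim that every integer-valued polynomial $p$ with positive leading coefficient is a finite sum of polynomials $\beta_{e,s}$ with $e\le\deg p+1$. For constant $p$ this holds because $\beta_{1,0}=1$. If $p$ has degree $e-1\ge1$, then its leading coefficient is $b/(e-1)!$ for a positive integer $b$. The coefficient of $n^{e-2}$ in $\beta_{e,s}$ tends to $-\infty$ as $s$ grows. So for large $s$ the integer-valued polynomial $p-b\beta_{e,s}$ has degree $e-2$ and positive leading coefficient. The claim follows by induction.

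Write $p_0$ and $p_1$ as such sums, using the empty sum for the zero polynomial. Choose $c\ge2$ larger than every $e$ which occurs. Let $L$ be the direct sum with one summand $A_e[2s+\varepsilon]$ for each term $\beta_{e,s}$ of $p_\varepsilon$, where $\varepsilon=0,1$. By Lemma \ref{lem:explicit}(1), $\dim_kH_{2n+\varepsilon}(L)=p_\varepsilon(n)$ for $n\gg0$. Theorem \ref{thm:realize} gives a pair with $\Tor_i^R(M,N)\cong H_i(L)$ for $i\gg0$.
\end{proof}

Lastly, the number $c$ in the theorem of Bergh and Jorgensen (Remark \ref{rem:known}) cannot be lowered.

\begin{theorem}\label{thm:gap}
For every $c\ge2$ there are modules $M,N$ over an Artinian complete intersection of embedding dimension $3c-1$ such that $N$ has complexity $c$ and
\[ Z(M,N)=\{1,\ldots,c-1\}. \]
\end{theorem}

\begin{proof}
The module $L=k[c]\oplus k[c+1]$ is balanced. Its homology $\Gamma[c]\oplus\Gamma[c+1]$ is nonzero exactly in the degrees $i\ge c$. Apply Theorem \ref{thm:realize} with $\sigma=c+1$. The map $\Tor_i^R(M,N)\to H_i(L)$ is then injective for $i\ge1$ and bijective for $i\ge2$.
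\end{proof}

\section{Tor is not rigid over complete intersection domains}

In this section $k$ is algebraically closed. So far we have only used the case $m=c$ of Definition \ref{def:Q}. A larger value of $m$ moves the singular locus of $Q$ into high codimension, which leads to the following result.

\begin{theorem}\label{thm:domain}
Let $d\ge1$ and let $L$ be a balanced $E$-module with $L_s=0$ for $s>\sigma$. There are a local complete intersection domain $R$ of dimension $d$ with an isolated singularity, an $R$-module $M$ of finite length and a maximal Cohen--Macaulay $R$-module $N$ for which Theorem \ref{thm:realize}(1) holds.

Consequently, all the initial segments, vanishing sets and pairs of polynomials found in \S5 occur for such pairs.
\end{theorem}

\begin{proof}
Take $m=c+d+1$, so that $q=d+1\ge2$. Let $X\subset\operatorname{Spec}S$ be defined by the $f_i$, and let $Y\subset X$ be the linear subspace where all the $x_j$ vanish. By Lemma \ref{lem:Q}, $X$ is a complete intersection which is smooth outside the subset $Y$ of codimension $q$. So $X$ is normal. Being a cone, it is connected, and hence irreducible.

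Let $M$ be given by Theorem \ref{thm:overQ} and choose $t\ge2$ with $\fm^tM=0$. The monomials of degrees $t$ and $t+1$ span a linear system which defines an immersion of $\operatorname{Spec}S\setminus\{0\}$ into a projective space. Let $g=g_1,\ldots,g_r$ be general members of this system, where
\[ r=\dim X-d=2c+d+1=\dim Y+1, \]
and let $X'\subset X$ be their zero scheme. By Bertini's theorems \cite[Th\'eor\`eme 6.3]{Jou}, $X'\setminus Y$ is smooth and irreducible of dimension $d$. Since $r>\dim Y$, the only point of $X'\cap Y$ is the origin.

Every component of $X'$ has dimension at least $d\ge1$, so $X'$ is irreducible of dimension $d$. It is therefore a complete intersection. It is generically reduced and Cohen--Macaulay, hence integral. So $g$ is a $Q$-regular sequence, and $R=Q/(g)$ is a $d$-dimensional domain with an isolated singularity. As $g$ annihilates $M$, Lemma \ref{lem:basechange} proves the first assertion. The second follows by taking for $L$ the modules used in \S5.
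\end{proof}

\begin{corollary}\label{cor:curve}
There are torsion-free modules $M',N$ over a one-dimensional local complete intersection domain $R$ such that $M'\otimes_RN$ is torsion-free and $Z(M',N)$ is the set of even positive integers.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:domain} with $d=1$, $c=2$ and $L=A_1$. Then $Z(M,N)$ is the set of odd positive integers. Choose an exact sequence $0\to M'\to R^b\to M\to0$. Since $\Tor_1^R(M,N)=0$, the module $M'\otimes_RN$ embeds in the torsion-free module $N^b$. Moreover $\Tor_i^R(M',N)\cong\Tor_{i+1}^R(M,N)$ for $i\ge1$.
\end{proof}

\begin{remark}
Two questions are not settled here.
\begin{itemize}
\item We do not know whether $5$ is the least embedding dimension of an Artinian complete intersection over which Tor is not rigid.
\item Huneke and Wiegand \cite{HW} conjectured that a torsion-free module $M$ over a one-dimensional Gorenstein local domain $R$ is free whenever $M\otimes_R\Hom_R(M,R)$ is torsion-free. Counterexamples were recently given in \cite{CGI,Pha}. Our two modules are not dual to each other, so they do not decide that conjecture for complete intersections. They do show that it cannot be proved there by establishing rigidity of Tor for all pairs.
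\end{itemize}
\end{remark}

\appendix
\section{Explicit computations over the exterior algebra}\label{app}

For $I\subset\{0,\ldots,c-1\}$, let $E_I\subset E$ be the exterior algebra and $\Gamma_I\subset\Gamma$ the divided power algebra on the variables with index in $I$. Let $C_I$ be the complex $E_I\otimes_k\Gamma_I$ with differential $\sum_{i\in I}\xi_i\otimes\chi_i$.

In $C_{\{i\}}$ the differential sends $y_i^{(n)}$ to $\xi_iy_i^{(n-1)}$ for every $n\ge1$. So in any characteristic its homology is $k$, spanned by the class of $1$. Since $C_I$ is the tensor product of the complexes $C_{\{i\}}$ with $i\in I$, the K\"unneth formula gives
\begin{equation}\label{eq:acyclic}
H(C_I)=k\cdot1.
\end{equation}

\subsection{Proof of Lemma \ref{lem:explicit}(1)}
Put $I=\{0,\ldots,c-e-1\}$ and let $J$ be its complement. Then $C(A_e)=C_I\otimes_k\Gamma_J$, where $\Gamma_J$ has zero differential. By \eqref{eq:acyclic} we get $H(A_e)\cong\Gamma_J$. This is a divided power algebra on $e$ generators of degree $2$, so its part of degree $2n$ has dimension $\binom{n+e-1}{e-1}$.

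\subsection{Proof of Lemma \ref{lem:explicit}(2)}
For $j=0$ the statement follows from (1), so let $j\ge1$. Put $J=\{1,\ldots,c-1\}$ and let $\overline C$ be the quotient of $C_J$ by its part of exterior degree greater than $j$. Then $C(D_j)=C_{\{0\}}\otimes_k\overline C$, and hence $H(D_j)\cong H(\overline C)$.

The differential raises the exterior degree by one. So in exterior degrees less than $j$, the complexes $\overline C$ and $C_J$ have the same homology, which is $k\cdot1$ by \eqref{eq:acyclic}. In exterior degree $j$, the homology of $\overline C$ is a quotient of $(E_J)_j\otimes_k\Gamma_J$, and so it lies in the total degrees $j,j+2,j+4,\ldots$.

It remains to exclude total degree $j$. The elements of $(E_J)_j\otimes1$ are cycles in $C_J$. As $j\ge1$, they are boundaries by \eqref{eq:acyclic}, and they remain boundaries in $\overline C$. This proves the lemma.

\end{document}
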